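\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Lyapunov-Volume rigidity for manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the mean volume of balls in the universal cover of a closed manifold without conjugate points, in terms of the Lyapunov spectrum of its Liouville measure. Equality holds at a single radius if and only if the manifold is locally symmetric, of any rank. This extends Croke's comparison with Euclidean space to all symmetric spaces of nonpositive curvature. As an application, the volume entropy rigidity theorem of Ledrappier and Wang remains true when the Ricci curvature bound is replaced by a bound on the Jacobian of the exponential map at one radius.
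\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the extent to which the dynamics of a geodesic flow forces metric balls to be large. In a symmetric space of nonpositive curvature the two are tied by an explicit formula: the volume density at distance $t$ in the direction $v$ is $\prod_i\sinh(\lambda_it)/\lambda_i$, where the $\lambda_i\ge0$ are the Lyapunov exponents of $v$. We show that this formula gives the least possible mean volume on every closed manifold without conjugate points, and that only locally symmetric spaces attain it. We refer to this as {\it Lyapunov-Volume rigidity}. Both the averaging and the absence of conjugate points are needed (see Examples \ref{eg.center} and \ref{eg.conj}).

The closest earlier result is due to Croke \cite{Cr}. Averaging along the geodesic flow, he proved that the universal cover of a closed manifold without conjugate points has at least Euclidean asymptotic volume, with equality only in the flat case. His theorem is one of the ingredients in the work of Burago and Ivanov on the Hopf conjecture \cite{BI}. The method goes back to Berger and Kazdan \cite{Be,BK}, whose model is the round sphere; see \cite{BV} for recent progress in that setting. All these models have constant curvature, and the Euclidean one gives no exponential growth.

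Hyperbolicity does appear in inequalities that involve curvature. Let $\mu$ be the Liouville probability measure on the unit tangent bundle $SM$ of a closed $n$-manifold, and let $h_\mu$ be its entropy. Freire and Ma\~n\'e \cite{FM} proved that $h_\mu^2\le-(n-1)\int\Ric\,d\mu$ if there are no conjugate points. For nonpositive curvature, Ballmann and Wojtkowski \cite{BW}, extending Osserman and Sarnak \cite{OS}, proved that $h_\mu\ge\int\tr\sqrt{-R(\cdot,v)v}\,d\mu$, with equality exactly for locally symmetric spaces. These results leave the following question, for which we do not know a printed source.

\begin{problem}
Is there a volume comparison for manifolds without conjugate points, free of curvature assumptions, whose equality cases are all the locally symmetric spaces of nonpositive curvature?
\end{problem}

Our answer requires some notation. Put $d=n-1$, $\sh_\lambda(t)=\sinh(\lambda t)/\lambda$ and $\sh_0(t)=t$. For $\mu$-almost every $v$, the Lyapunov exponents transverse to the flow are $\pm\lambda_1(v),\dots,\pm\lambda_d(v)$, with $\lambda_i(v)\ge0$. Define
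\begin{align*}
 V(r)&=\frac1{\vol M}\int_M\vol B_r(\tilde x)\,dx,\\
 V_\lambda(r)&=\vol(\mathbb S^d)\int_0^r\!\!\int_{SM}\prod_{i=1}^d\sh_{\lambda_i(v)}(t)\,d\mu(v)\,dt,
\end{align*}
where $\tilde x$ is a lift of $x$ to the universal cover $\tilde M$.

\begin{thmA}[Lyapunov-Volume rigidity]
Let $M$ be a closed Riemannian manifold without conjugate points. Then $V(r)\ge V_\lambda(r)$ for every $r>0$. Moreover,
\begin{enumerate}
\renewcommand{\labelenumi}{(A.\arabic{enumi})}
\item if $V(r)=V_\lambda(r)$ for one $r>0$, then $M$ is locally symmetric;
\item if $M$ is locally symmetric, then $V(r)=V_\lambda(r)$ for all $r>0$;
\item if the Lyapunov spectrum is constant $\mu$-almost everywhere and $\liminf_{r\to\infty}V(r)/V_\lambda(r)=1$, then $M$ is locally symmetric.
\end{enumerate}
\end{thmA}

The function $V_\lambda$ is unchanged by $C^1$ conjugacies of geodesic flows that preserve $\mu$. Thus, among metrics without conjugate points in such a conjugacy class, a locally symmetric metric minimizes $V(r)$ for all $r$ at once. If we retain only the entropy, we obtain a form of G\"unther's inequality in which $h_\mu$ replaces the upper curvature bound.

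\begin{cor}\label{cor.entropy}
Let $M$ be as in Theorem A, and let $H(r)$ be the volume of an $r$-ball in the simply connected $n$-dimensional space of constant curvature $-(h_\mu/d)^2$. Then $V(r)\ge H(r)$ for all $r>0$. Each of the following holds if and only if $M$ has constant curvature.
\begin{enumerate}
\item $V(r)=H(r)$ for some $r>0$.
\item $\liminf_{r\to\infty}V(r)/H(r)=1$.
\end{enumerate}
\end{cor}

Corollary \ref{cor.entropy} contains the comparison with Euclidean space, and it gives the inequality of Freire and Ma\~n\'e as $r\to0$.

The estimate behind Theorem A holds for every invariant measure carried by geodesics without conjugate points. It therefore has consequences for arbitrary closed manifolds. Write $h_{\vol}=\lim_{r\to\infty}r^{-1}\log\vol B_r(\tilde x)$ for the volume entropy.

\begin{thm*}[Ledrappier--Wang \cite{LW}; see also \cite{Liu}]
A closed manifold with $\Ric\ge-d$ satisfies $h_{\vol}\le d$, with equality if and only if it has constant curvature $-1$.
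\end{thm*}

Let $j(v,t)$ be the volume density in polar coordinates. Let $\mathcal L\subset SM$ be the set of vectors whose geodesics lift to lines, that is, to complete minimizing geodesics of $\tilde M$. By Bishop's inequality, $\Ric\ge-d$ implies $j(v,t)\le\sinh^dt$ for all $v\in\mathcal L$ and $t>0$. We show that this consequence, at a single radius, is enough.

\begin{thm}\label{thm.LW}
Let $M$ be a closed Riemannian manifold, possibly with conjugate points. Suppose that there is $r>0$ such that $j(v,r)\le\sinh^dr$ for all $v\in\mathcal L$. Then $h_{\vol}\le d$, with equality if and only if $M$ has constant curvature $-1$.
\end{thm}

As in \cite{BK} and \cite{Cr}, the proof expresses $j$ through the determinant of an integral of positive matrices and then averages along the flow. Minkowski's determinant inequality, the usual tool at this point, is sharp only for proportional matrices. It therefore cannot detect a model with two different exponents. We instead make the Jacobi equation triangular over a compact extension of the flow, a device of Perron and Oseledets \cite{Os}, and factor the determinant into Schur complements. Each factor is superadditive and sees exactly one exponent.

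Section 1 states the comparison for a general invariant measure, deduces Theorem A and Corollary \ref{cor.entropy}, and gives examples. Section 2 collects the tools. The inequality is proved in Section 3. Its equality case and its dependence on the radius are treated in Section 4. Section 5 contains the proof of Theorem \ref{thm.LW} and a quantitative version of (A.1).

\medskip
{\bf Conventions and Notations}
\begin{itemize}
\item $M$: a closed connected $C^\infty$ Riemannian manifold of dimension $n=d+1\ge2$.
\item $\gamma_v$, $\varphi_t$: the geodesic with initial vector $v\in SM$, and the geodesic flow.
\item $R_v=R(\cdot,v)v$ and $R'_v=(\nabla_vR)(\cdot,v)v$: symmetric operators on $v^\perp$. Along $\gamma_v$ we use a parallel orthonormal frame and write $R(t)$ for the matrix of $R_{\varphi_tv}$.
\item $j(v,t)=\det J(t)$, where $J''+RJ=0$, $J(0)=0$ and $J'(0)=I$.
\item $\mathcal N$: the set of $v\in SM$ such that $\gamma_v\colon\R\to M$ has no conjugate points. It contains $\mathcal L$.
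\item $e_1,\dots,e_d$: the standard basis of $\R^d$.
\item $A^\top$, $A^{-\top}$: the transpose of a matrix, and its inverse.
\item All invariant measures are Borel probability measures.
\end{itemize}

\section{Lyapunov-Volume rigidity and examples}

Let $m$ be an ergodic invariant measure with $m(\mathcal N)=1$ and transverse exponents $\pm\lambda_1,\dots,\pm\lambda_d$, where $\lambda_i\ge0$. We define its {\it volume excess} at $t>0$ by
$$\psi_m(t)=\int\log j(v,t)\,dm(v)-\sum_{i=1}^d\log\sh_{\lambda_i}(t).$$

\begin{thm}\label{main.thm}
For every such $m$ and every $r>0$, the following hold.
\begin{enumerate}
\item $\psi_m(r)\ge0$.
\item If $\psi_m(r)=0$, then for every $v\in\supp m$ we have $R'_v=0$, and the eigenvalues of $R_v$ are $-\lambda_1^2,\dots,-\lambda_d^2$.
\item $\psi_m(t)\ge\frac rt\big\lfloor\frac tr\big\rfloor\psi_m(r)$ for all $t\ge r$. In particular, $\psi_m(t)\to\sup\psi_m$ as $t\to\infty$.
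\end{enumerate}
\end{thm}

\begin{proof}[\bf Proof of Theorem A]
Let $\mu=\int m_v\,d\mu(v)$ be the ergodic decomposition. Write $\psi_v=\psi_{m_v}$ and $\Theta_v(t)=\prod_i\sh_{\lambda_i(v)}(t)$. The exponential maps of $\tilde M$ are diffeomorphisms, so
$$V(r)=\vol(\mathbb S^d)\int_0^r\!\!\int j(v,t)\,d\mu\,dt.$$
Jensen's inequality on each ergodic component gives
\begin{equation}\label{e.jensen}
\int j(v,t)\,d\mu\ge\int\Theta_v(t)\,e^{\psi_v(t)}\,d\mu.
\end{equation}
By Theorem \ref{main.thm} (1), $V(r)\ge V_\lambda(r)$.

If equality holds, then $\psi_v(t)=0$ for almost all $(v,t)\in SM\times(0,r)$. By Theorem \ref{main.thm} (2), $R'$ vanishes on the support of almost every ergodic component. Hence it vanishes $\mu$-almost everywhere, and then everywhere. Lemma \ref{lem.alg} gives $\nabla R=0$, which is (A.1).

If $M$ is locally symmetric, then $R(t)$ is constant along each geodesic. It has no positive eigenvalue, since there are no conjugate points. Solving the Jacobi equation, we see that its eigenvalues are $-\lambda_i(v)^2$ and that $j(v,t)=\Theta_v(t)$. This proves (A.2).

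Finally, put $\Psi(t)=\int\psi_v(t)\,d\mu$. The argument for (A.1) and Theorem \ref{main.thm} (3) show that
\begin{equation}\label{e.Psi}
\liminf_{t\to\infty}\Psi(t)\ge\Psi(r)>0\quad\text{for all $r>0$, unless $M$ is locally symmetric.}
\end{equation}
If $\Theta_v=\Theta$ does not depend on $v$, the right side of \eqref{e.jensen} is at least $\Theta(t)e^{\Psi(t)}$. Since $V_\lambda(r)\to\infty$, we obtain $\liminf V/V_\lambda\ge e^{\Psi(1)}$, and (A.3) follows.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor.entropy}]
Let $a=h_\mu/d$. By Pesin's formula, $a$ is the mean of $\lambda_i(v)$ over $i$ and $v$. Put
$$D(t)=\int\sum_i\log\sh_{\lambda_i(v)}(t)\,d\mu-d\log\sh_a(t).$$
We have $D(0+)=0$ and $\partial_t\log\sh_\lambda(t)=\lambda\coth(\lambda t)$. The last function is strictly convex in $\lambda$. Hence $D$ is strictly increasing, unless all $\lambda_i$ equal $a$ almost everywhere, in which case $D=0$. By Jensen's inequality,
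$$\int j(v,t)\,d\mu\ge\sh_a(t)^d\,e^{\Psi(t)+D(t)}.$$
Thus $V\ge H$. In view of \eqref{e.Psi}, either of the conditions (1) and (2) forces $D=0$ and $\nabla R=0$. Then $R_v=-a^2I$ for every $v$. The converse is immediate.
\end{proof}

The next examples show why the statements take the form they do.

\begin{example}[Higher rank]
Let $M$ be a product of two closed hyperbolic surfaces. A unit vector making the angle $\alpha\in[0,\pi/2]$ with the first factor has exponents $\cos\alpha$, $\sin\alpha$ and $0$. Equality holds in Theorem A. It would be lost if the exponents were replaced by their means.
\end{example}

\begin{example}[Individual balls]\label{eg.center}
Let $M$ be a closed nonpositively curved surface of genus two that contains a flat disk. By \cite{BW}, $h_\mu>0$, so $V_\lambda(r)>\pi r^2$. A small ball inside the flat disk therefore has area less than $V_\lambda(r)$.
\end{example}

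\begin{example}[Conjugate points]\label{eg.conj}
On a round sphere all exponents vanish, and $V(r)<V_\lambda(r)$ for every $r>0$.
\end{example}

\begin{example}[Topological entropy]
Let $M$ be a closed surface of nonconstant negative curvature, and let $\bar K$ be the mean of its Gauss curvature. Katok \cite{Ka} proved that $h_{\rm top}^2>-\bar K$. Since $V(r)=\pi r^2(1-\bar Kr^2/12+o(r^2))$, Corollary \ref{cor.entropy} fails for small $r$ if $h_\mu$ is replaced by $h_{\rm top}$.
\end{example}

\section{Preliminaries}

We first list the known results that we use. Fix $\kappa>0$ such that the sectional curvature of $M$ is at least $-\kappa^2$.

\begin{thm}[\cite{Gr}, \cite{Eb}]\label{thm.green}
A vector $v$ belongs to $\mathcal N$ if and only if the Riccati equation $U'+U^2+R=0$ along $\gamma_v$ has a symmetric solution defined on $\R$. Every such solution satisfies $\|U(t)\|\le\kappa$.
\end{thm}

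\begin{thm}[\cite{Os}; see also \cite{Ar}]\label{thm.tri}
Let $A(z,t)$ be a continuous cocycle of invertible triangular matrices over a continuous flow on a compact metric space, and let $\nu$ be an ergodic invariant measure. The Lyapunov exponents of $A$, with multiplicity, are the numbers $\int\log|A_{ii}(z,1)|\,d\nu$.
\end{thm}

\begin{lem}[cf. \cite{Bes}, 2.35]\label{lem.alg}
A tensor with the symmetries of $\nabla R$ vanishes if the associated operators $R'_v$ vanish for all $v$. Consequently, at every $x\in M$,
$$|\nabla R|^2\le C(n)\int_{S_xM}|R'_v|^2\,dv.$$
\end{lem}

The second assertion follows from the first because all norms on a finite dimensional space are equivalent.

\begin{thm}\label{thm.dyn}
The geodesic flow of $M$ has the following properties.
\begin{enumerate}
\item {\rm(\cite{Ru}, \cite{Pe})} Every ergodic measure $m$ satisfies $h_m\le\sum_i\lambda_i$. For the Liouville measure, $h_\mu=\int\sum_i\lambda_i(v)\,d\mu$.
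\item {\rm(\cite{LY})} If $m$ is ergodic and $h_m=\sum_i\lambda_i>0$, then its conditional measures on unstable manifolds are absolutely continuous, with positive densities. In particular, for $m$-almost every $v$, the set $\supp m$ contains a neighborhood of $v$ in the unstable manifold $W^u(v)$.
\item {\rm(\cite{Ne})} The function $m\mapsto h_m$ is upper semicontinuous.
\item {\rm(\cite{KH}, Theorem 9.6.7)} If $h_{\vol}>0$, then the topological entropy of the flow on the compact invariant set $\mathcal L$ is at least $h_{\vol}$.
\end{enumerate}
\end{thm}

We also need some linear algebra. Let $L_i=e_i+\operatorname{span}(e_{i+1},\dots,e_d)$. For a positive definite symmetric matrix $P$, put
$$p_i(P)=\min_{x\in L_i}x^\top Px.$$

\begin{lem}[Schur complements]\label{lem.schur}
Let $P$ and $Q$ be positive definite. Let $T$ be upper triangular with positive diagonal entries $y_1,\dots,y_d$.
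\begin{enumerate}
\item $\det P=\prod_ip_i(P)$ and $p_i(P+Q)\ge p_i(P)+p_i(Q)$.
\item $p_i(T^{-1}PT^{-\top})=y_i^{-2}p_i(P)$.
\item Suppose that $T=T(s)$ depends continuously on $s\in[0,t]$, and put $x_i(s)=y_i(s)^{-1}T(s)^\top e_i\in L_i$. Then
$$p_i\Big(\int_0^tT^{-1}T^{-\top}ds\Big)=\int_0^ty_i^{-2}\,ds+\min_{x\in L_i}\int_0^t\big|T^{-\top}(x-x_i(s))\big|^2ds.$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_i$ be the submatrix of $P$ with indices $i,\dots,d$, and set $\det P_{d+1}=1$. Completing the square gives $p_i(P)=\det P_i/\det P_{i+1}$, so the product telescopes. A minimum of linear functions of $P$ is superadditive. This proves (1).

The matrix $T^{-\top}$ is lower triangular and maps $L_i$ onto $y_i^{-1}L_i$. This proves (2).

For $x\in L_i$ we have $T^{-\top}x=y_i^{-1}e_i+T^{-\top}(x-x_i)$, and the second term lies in the span of $e_{i+1},\dots,e_d$. Hence $|T^{-\top}x|^2=y_i^{-2}+|T^{-\top}(x-x_i)|^2$. Integrating in $s$ and minimizing in $x$ gives (3).
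\end{proof}

\section{Triangular Jacobi tensors and volume comparison}

In this section and the next, $m$ is as in Theorem \ref{main.thm}.

Let $Z$ be the set of triples $z=(v,U,E)$ with the following properties: $v\in SM$; $E$ is an orthonormal frame of $v^\perp$; and $U$ is a symmetric operator on $v^\perp$ such that the Riccati solution $U(t)$ along $\gamma_v$ with $U(0)=U$ exists for all $t\in\R$. By Theorem \ref{thm.green}, these solutions are uniformly bounded, so global existence passes to limits. Thus $Z$ is compact. Its projection to $SM$ is $\mathcal N$.

Given $z\in Z$, we write operators along $\gamma_v$ as matrices in the parallel frame extending $E$. Let $Y(z,t)$ solve
$$Y'=U(t)Y,\qquad Y(0)=I.$$
Then $Y$ is invertible and $Y''+RY=0$. The Gram--Schmidt process gives a unique factorization
$$Y(z,t)=O(z,t)\,T(z,t),$$
with $O$ orthogonal and $T$ upper triangular with positive diagonal entries $y_i(z,t)$.

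Define $\Phi_tz=(\varphi_tv,U(t),E_t)$, where $E_t$ is the frame formed by the columns of $O(z,t)$. In the parallel frame of $z$, the Jacobi tensor attached to $\Phi_tz$ is $s\mapsto Y(z,t+s)T(z,t)^{-1}$. By uniqueness of the factorization, $\Phi$ is a continuous flow on $Z$ covering $\varphi$, and
\begin{equation}\label{e.cocycle}
T(z,t+s)=T(\Phi_tz,s)\,T(z,t).
\end{equation}
For $t>0$ consider the positive definite matrix
$$P(z,t)=\int_0^tY^{-1}Y^{-\top}ds=\int_0^tT^{-1}T^{-\top}ds.$$
It follows from \eqref{e.cocycle} that
\begin{equation}\label{e.P}
P(z,t+s)=P(z,t)+T(z,t)^{-1}P(\Phi_tz,s)\,T(z,t)^{-\top}.
\end{equation}

\begin{lem}\label{lem.lift}
There is an ergodic $\Phi$-invariant measure $\nu$ on $Z$ that projects to $m$.
\end{lem}

\begin{proof}
The projection $Z\to\mathcal N$ is a continuous surjection of compact metric spaces, so some probability measure on $Z$ projects to $m$. Any weak limit of its time averages is invariant and also projects to $m$. The invariant lifts therefore form a nonempty compact convex set. Since $m$ is ergodic, this set is a face of the set of all invariant measures on $Z$. Its extreme points are thus ergodic.
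\end{proof}

Fix such a measure $\nu$. By \eqref{e.cocycle}, the continuous function $t\mapsto\int\log y_i(z,t)\,d\nu$ is additive. Hence there are numbers $\chi_i$ such that
\begin{equation}\label{e.chi}
\int\log y_i(z,t)\,d\nu=\chi_it.
\end{equation}

\begin{lem}[Factorization of the density]\label{lem.factor}
The numbers $|\chi_1|,\dots,|\chi_d|$ are a permutation of $\lambda_1,\dots,\lambda_d$. For all $z=(v,U,E)\in Z$ and $t>0$,
$$j(v,t)=\prod_{i=1}^dy_i(z,t)\,p_i(P(z,t)).$$
\end{lem}

\begin{proof}
Let $J$ be a Jacobi field normal to $\gamma_v$, and put $K=J'-UJ$. The Riccati equation gives $K'=-UK$. Since $U$ is symmetric, $Y^{-\top}$ solves the same equation. Therefore
$$K(t)=Y^{-\top}K(0),\qquad J(t)=Y\big(J(0)+P\,K(0)\big).$$
We read $J(t)$ and $K(t)$ in the frame $E_t$, that is, we multiply them by $O^\top$. The transverse differential of the geodesic flow then becomes the cocycle
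$$\begin{pmatrix}T&TP\\0&T^{-\top}\end{pmatrix}.$$
The change of coordinates and its inverse are uniformly bounded on $Z$, so the exponents are unchanged. After reversing the order of the last $d$ coordinates, the cocycle is triangular, with diagonal entries $y_i$ and $y_i^{-1}$. By Theorem \ref{thm.tri}, its exponents are $\pm\chi_1,\dots,\pm\chi_d$. This proves the first assertion.

The Jacobi tensor with $J(0)=0$ and $J'(0)=I$ is $YP$. As $\det Y>0$, we have $\det Y=\prod_iy_i$. The second assertion now follows from Lemma \ref{lem.schur} (1).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main.thm} (1)]
Put
$$F_i(t)=\int_0^te^{-2\chi_is}ds,\qquad\psi_i(t)=\int\log p_i(P(z,t))\,d\nu-\log F_i(t).$$
Since $e^{\chi_it}F_i(t)=\sh_{|\chi_i|}(t)$, Lemma \ref{lem.factor} and \eqref{e.chi} give
\begin{equation}\label{e.sum}
\psi_m(t)=\sum_{i=1}^d\psi_i(t).
\end{equation}
Let $w_{i,t}$ be the probability measure $F_i(t)^{-1}e^{-2\chi_is}ds$ on $[0,t]$, and let
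$$u_i(z,s)=2\chi_is-2\log y_i(z,s).$$
Define
\begin{align*}
a_i(z,t)&=\log p_i(P(z,t))-\log\int_0^ty_i(z,s)^{-2}ds,\\
b_i(z,t)&=\log\int e^{u_i(z,s)}\,dw_{i,t}(s)-\int u_i(z,s)\,dw_{i,t}(s).
\end{align*}
We have $a_i\ge0$ by Lemma \ref{lem.schur} (3), and $b_i\ge0$ by Jensen's inequality. Moreover, $\int_0^ty_i^{-2}ds=F_i(t)\int e^{u_i}dw_{i,t}$, while $\int u_i(z,s)\,d\nu=0$ for each $s$ by \eqref{e.chi}. Therefore
\begin{equation}\label{e.defect}
\psi_i(t)=\int\big(a_i(z,t)+b_i(z,t)\big)\,d\nu\ge0.
\end{equation}
Summing over $i$ finishes the proof.
\end{proof}

\section{Equality and change of radius}

We keep the notation of Section 3 and write $\chi=\operatorname{diag}(\chi_1,\dots,\chi_d)$. With $x_i$ as in Lemma \ref{lem.schur} (3), the rows of $T$ are given by
\begin{equation}\label{e.rows}
T(z,s)^\top e_i=e^{\chi_is-u_i(z,s)/2}\,x_i(z,s),\qquad x_i(z,0)=e_i,\quad u_i(z,0)=0.
\end{equation}

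\begin{proof}[\bf Proof of Theorem \ref{main.thm} (2)]
Suppose that $\psi_m(r)=0$. By \eqref{e.sum} and \eqref{e.defect}, for $\nu$-almost every $z=(v,U,E)$ we have $a_i(z,r)=b_i(z,r)=0$ for all $i$. Fix such a point.

By Lemma \ref{lem.schur} (3), the equality $a_i=0$ forces $x_i(z,\cdot)$ to be constant on $[0,r]$. By strict convexity of the exponential, $b_i=0$ forces $u_i(z,\cdot)$ to be constant there. Hence \eqref{e.rows} gives $T(z,s)=e^{s\chi}$ for $0\le s\le r$. On this interval,
$$U=Y'Y^{-1}=O'O^\top+O\chi O^\top.$$
The matrices $U$ and $O\chi O^\top$ are symmetric, and $O'O^\top$ is skew-symmetric. Thus $O'=0$, so that $O=I$ and $U=\chi$. The Riccati equation gives $R(s)=-\chi^2$ on $[0,r]$.

In particular, for $m$-almost every $v$ we have $R'_v=0$, and $R_v$ has eigenvalues $-\lambda_1^2,\dots,-\lambda_d^2$. Both conditions are closed, so they hold on $\supp m$.
\end{proof}

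The next lemma shows that an excess at one radius persists at all larger radii.

\begin{lem}[Subdivision]\label{lem.subdiv}
If $[0,t]$ is divided into intervals $I_1,\dots,I_N$ of positive lengths $|I_l|$, then
$$\psi_i(t)\ge\sum_{l=1}^Nw_{i,t}(I_l)\,\psi_i(|I_l|).$$
\end{lem}

\begin{proof}
Let $t_l$ be the left endpoint of $I_l$, and put
$$c_l=w_{i,t}(I_l)=e^{-2\chi_it_l}F_i(|I_l|)/F_i(t).$$
By \eqref{e.P} and Lemma \ref{lem.schur} (1) and (2),
$$p_i(P(z,t))\ge\sum_lq_l(z),\qquad q_l(z)=y_i(z,t_l)^{-2}\,p_i\big(P(\Phi_{t_l}z,|I_l|)\big).$$
Since $\sum c_l=1$, concavity of the logarithm gives $\log\sum q_l\ge\sum c_l\log(q_l/c_l)$. By \eqref{e.chi} and the invariance of $\nu$,
$$\int\log\frac{q_l}{c_l}\,d\nu=-2\chi_it_l+\psi_i(|I_l|)+\log F_i(|I_l|)-\log c_l=\psi_i(|I_l|)+\log F_i(t).$$
Multiplying by $c_l$ and summing proves the lemma.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main.thm} (3)]
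Let $k=\lfloor t/r\rfloor$ and fix $i$. The density of $w_{i,t}$ is monotone. Divide $[0,t]$ into $k$ intervals of length $r$ and a remainder, possibly empty, placed at the end where the density is smallest. The $k$ intervals then have total measure at least $kr/t$. The remainder contributes a nonnegative term in Lemma \ref{lem.subdiv}, by \eqref{e.defect}. Hence $\psi_i(t)\ge(kr/t)\psi_i(r)$. Summing over $i$ gives the inequality. It implies $\liminf_{t\to\infty}\psi_m(t)\ge\psi_m(r)$ for every $r$, which is the last assertion.
\end{proof}

\section{Applications}

Our first application uses a measure of maximal entropy on $\mathcal L$ in place of the Liouville measure.

\begin{proof}[\bf Proof of Theorem \ref{thm.LW}]
We may assume that $h_{\vol}>0$. By Theorem \ref{thm.dyn} (3) and (4), the variational principle and the ergodic decomposition, there is an ergodic measure $m$ on $\mathcal L$ with $h_m\ge h_{\vol}$. Put $a=\frac1d\sum_i\lambda_i$. The function
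$$\lambda\mapsto\log\sh_\lambda(r)=\log\Big(\frac12\int_{-r}^re^{\lambda s}ds\Big)$$
is strictly convex, and it is strictly increasing on $[0,\infty)$. The hypothesis and Theorem \ref{main.thm} (1) give
$$d\log\sh_1(r)\ge\int\log j(v,r)\,dm=\psi_m(r)+\sum_i\log\sh_{\lambda_i}(r)\ge d\log\sh_a(r).$$
Thus $a\le1$. By Theorem \ref{thm.dyn} (1), $h_{\vol}\le h_m\le da\le d$.

Suppose that $h_{\vol}=d$. Then all the inequalities above are equalities. Hence every $\lambda_i$ equals $1$, $\psi_m(r)=0$, and $h_m=\sum_i\lambda_i$. By Theorem \ref{main.thm} (2), $R_v=-I$ on the compact invariant set $\Lambda=\supp m$. Consequently $\Lambda$ is a uniformly hyperbolic set, whose unstable and stable spaces consist of the normal Jacobi fields with $J'=J$ and $J'=-J$. It remains to show that $\Lambda=SM$.

By Theorem \ref{thm.dyn} (2), for almost every $v$ the set $\Lambda$ contains a ball in $W^u(v)$ around $v$, of some radius $\rho(v)>0$. By recurrence, $\limsup_{t\to\infty}\rho(\varphi_{-t}v)>0$ almost everywhere. The backward flow contracts unstable manifolds, so $W^u(v)\subset\Lambda$ for almost every $v$. The inverse flow has the same entropy and the same positive exponents. Hence also $W^s(v)\subset\Lambda$ for almost every $v$. Local stable and unstable manifolds vary continuously on a hyperbolic set. Therefore, for some $\epsilon>0$,
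$$W^u_\epsilon(v)\cup W^s_\epsilon(v)\subset\Lambda\qquad\text{for every }v\in\Lambda.$$

Fix $v\in\Lambda$. The set $\Delta=\bigcup_{|t|<\epsilon}\varphi_tW^u_\epsilon(v)$ is a $(d+1)$-disk in $\Lambda$ transverse to the stable spaces. If $\epsilon$ is small, the $d$-disks $W^s_\epsilon(w)$, $w\in\Delta$, are pairwise disjoint and depend continuously on $w$. They give a continuous injection of an open $(2d+1)$-ball into $\Lambda$ whose image contains $v$. Since $\dim SM=2d+1$, invariance of domain shows that $\Lambda$ is open. As $SM$ is connected, $\Lambda=SM$, and $M$ has constant curvature $-1$. The converse is clear.
\end{proof}

Formula \eqref{e.defect} also measures how far $M$ is from being locally symmetric. The following estimate requires no bound on the diameter or the injectivity radius.

\begin{thm}[Stability]
Let $M$ have no conjugate points. Suppose that $|\nabla^lR|\le A$ for $0\le l\le k$, where $k\ge2$. If $V(1)\le(1+\delta)V_\lambda(1)$, then
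$$\frac1{\vol M}\int_M|\nabla R|^2\le C(n,k,A)\,\delta^{\theta},\qquad\theta=\frac{2k-2}{2k+5}.$$
\end{thm}

\begin{proof}
All constants $C$ depend only on $n$, $k$ and $A$. By Theorem \ref{thm.green}, $U$ is bounded by $C$, and so are the exponents. For $t\in[\frac12,1]$ we have $\Theta_v(t)\ge2^{-d}$, and Theorem \ref{main.thm} (3) gives $\psi_v(t)\ge\frac12\psi_v(\frac12)$. Hence \eqref{e.jensen} implies
\begin{equation}\label{e.small}
\int\psi_v(\tfrac12)\,d\mu\le C\delta.
\end{equation}

Fix an ergodic component $m$ of $\mu$ and its lift $\nu$. Define $\varepsilon(z)\ge0$ by
$$\varepsilon(z)^2=\sum_i\big(a_i(z,\tfrac12)+b_i(z,\tfrac12)\big),$$
so that $\int\varepsilon^2d\nu=\psi_m(\frac12)$. On $[0,\frac12]$, the matrices $Y$ and $Y^{-1}$ are bounded by $C$. The Jacobi equation bounds $Y$ in $C^{k+2}$. It follows that $T$, $T^{-1}$, $x_i$ and $u_i$ are bounded in $C^{k+2}$, and that $\varepsilon\le C$.

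Let $\bar x_i$ be the minimizer in Lemma \ref{lem.schur} (3) for $t=\frac12$, and let $\bar u_i=\int u_i\,dw_{i,1/2}$. On bounded ranges we have $\log(1+x)\ge x/C$ for $x\ge0$, and $e^x\ge1+x+x^2/C$. The definitions of $a_i$ and $b_i$ therefore give
$$\|x_i-\bar x_i\|_{L^2[0,1/2]}+\|u_i-\bar u_i\|_{L^2[0,1/2]}\le C\varepsilon.$$
Let $g$ be one of these two differences, and let $0<\eta\le\frac12$. Comparing $g$ on $[0,\eta]$ with its Taylor polynomial of degree $k+1$, we obtain
$$|g^{(l)}(0)|\le C\big(\eta^{-7/2}\varepsilon+\eta^{k-1}\big),\qquad l=1,2,3.$$
With $\eta=\min\{\frac12,\varepsilon^{2/(2k+5)}\}$, or $\eta\to0$ if $\varepsilon=0$, the right side is at most $C\varepsilon^\theta$. By \eqref{e.rows}, the derivatives of $W=T^\top T=Y^\top Y$ at $s=0$, up to order three, differ from those of $e^{2s\chi}$ by at most $C\varepsilon^\theta$.

On the other hand, the Riccati equation gives, at $s=0$,
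$$W'=2U,\qquad W''=2(U^2-R),\qquad W'''=-4(UR+RU)-2R'.$$
We conclude in turn that $|U-\chi|$, $|R+\chi^2|$ and $|R'|$ are at most $C\varepsilon^\theta$. Since $\theta<1$,
$$\int|R'_v|^2\,dm\le C\int\varepsilon^{2\theta}d\nu\le C\,\psi_m(\tfrac12)^\theta.$$
Integrating over the ergodic components and using Jensen's inequality and \eqref{e.small}, we get $\int|R'_v|^2d\mu\le C\delta^\theta$. Lemma \ref{lem.alg} completes the proof.
\end{proof}

\end{document}
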